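\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rems}[thm]{Remarks}
\renewcommand{\labelenumi}{(\roman{enumi})}
\def\zd{\mathbb{Z}^{d}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cG{\mathcal{G}}
\def\cO{\mathcal{O}}
\def\e{\mathrm{e}}
\def\con{\leftrightarrow}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\dist}{dist}

\title{Spectral asymptotics of the Laplacian on critical bond-percolation
graphs and the inequality $\beta<1$ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Neumann Laplacian on bond-percolation graphs in $\zd$ at the
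percolation threshold. The lower exponent of its integrated density of states at
the bottom of the spectrum lies in $]1/2,1]$ for all $d\ge2$. It takes the
mean-field value $1$ for $d\ge11$ and is strictly smaller than $1$ for $d=2,3$.
The estimate behind the strict inequality also yields
$\theta(p)\ge c(p-p_c)^{b}$ with $b<1$ for the percolation probability of
$\mathbb{Z}^3$. This is the three-dimensional counterpart of a theorem of Kesten
and Zhang. For $d=3$ we use recent one-arm and two-point estimates of Guo, Li and
Zeng.
\end{abstract}

\section{Introduction and summary}

Small eigenvalues of a graph Laplacian signal large pieces of the graph that are
poorly connected to each other. It is therefore natural that the percolation
transition shows up in the integrated density of states $N$ of the Neumann
Laplacian on Bernoulli bond-percolation graphs in $\zd$. For bond probabilities
$p$ below the threshold $p_c$, Kirsch and M\"uller \cite{KM} found a Lifshits
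tail. Above it, M\"uller and Stollmann \cite{MS} found a van Hove asymptotics.
On the appropriate logarithmic scales,
\begin{equation}\label{known}
 N(E)-N(0)\approx
 \begin{cases}\exp\{-E^{-1/2}\},&p<p_c,\\ E^{d/2},&p>p_c,\end{cases}
 \qquad\text{as } E\downarrow0.
\end{equation}
The behaviour at $p=p_c$ is posed as an open problem in \cite{MS}.

Non-rigorous scaling theory \cite{AO,HB} predicts a third law,
\begin{equation}\label{predicted}
 N(E)-N(0)\approx E^{\kappa},\qquad p=p_c.
\end{equation}
Above six dimensions $\kappa$ should take the mean-field value $1$. Below six
dimensions it should equal $d/d_w$, where $d_w$ is the walk dimension of critical
clusters, and this is about $0.8$ for $d=3$. On the rigorous side, Sobieczky
\cite{Sob} obtained upper bounds from moments of the cluster size, and a
polynomial lower bound in the plane. Random walk on critical clusters has been
analysed in high dimensions \cite{KN} and in the plane \cite{DMMY}. For
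$3\le d\le10$, even the absence of an infinite cluster at $p_c$ dates from 2026;
see \cite{Feng} for the history.

In this paper we define $\kappa$ as a lower limit and prove
\begin{equation}\label{summary}
 \tfrac12<\kappa\le1\quad(d\ge2),\qquad \kappa=1\quad(d\ge11),\qquad
 \kappa<1\quad(d=2,3).
\end{equation}
Thus both laws in \eqref{known} fail at $p_c$ in every dimension $d\ge2$. The
main point is the strict inequality for $d=3$. It says that the density of states
is unbounded at the lower spectral edge, whereas it vanishes there in both
neighbouring phases.

Small eigenvalues at $p_c$ are produced by edges whose removal splits a cluster
into two large parts. The mean-field value of $\kappa$ corresponds to the
classical lower bound on the number of such pivotal edges. We improve this bound
by a power. The same improvement shows that the percolation probability of
$\mathbb{Z}^3$ satisfies
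\begin{equation}\label{betaintro}
 \theta(p)\ge c\,(p-p_c)^{b}\qquad\text{for some } b<1.
\end{equation}
In terms of critical exponents, $\beta<1$. The bound with $b=1$ holds in all
dimensions \cite{CC,AB}. Kesten and Zhang \cite{KZ} proved \eqref{betaintro} in
two dimensions in 1987 by planar methods. To our knowledge, no exponent $b<1$ was
available for $\mathbb{Z}^3$. Simulations \cite{Wang} give $\beta\approx0.418$.

The argument concerns the set of points at which two distinct large clusters
touch. This set must be large enough to be hit by an independent large cluster.
A first-moment bound turns this into the mean-field estimate. But a set which is
only just that large, on all scales, has vanishing capacity and is not hit. We
prove a local form of this observation, and so gain a constant factor per scale.

Two recent results are essential: the path-comparison inequality of Feng
\cite{Feng} and the estimates of Guo, Li and Zeng \cite{GLZ} for $\mathbb{Z}^3$.
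Conditioning on the cluster of the target goes back to Duminil-Copin and Tassion
\cite{DT}. Resampling along an exploration and averaging over the radius of a box
are familiar from the decision-tree method \cite{OSSS,DRT}. For capacities with
dyadic kernels see \cite{LP}; a comparison of hitting probabilities with
capacities in $\mathbb{Z}^3$ is sketched in \cite{GLZ}. The new step is the
recursion \eqref{recursion} between scales.

Section~\ref{defs} contains the precise statements. In Section~\ref{allproof} we
prove the bounds that hold in every dimension. Section~\ref{strictproof} derives
the strict inequalities from an estimate on pivotal edges, which is proved in
Section~\ref{keyproof}.

\section{Definitions and precise formulations}\label{defs}

Let $d\ge2$. Under $\PP_p$, the nearest-neighbour edges of $\zd$ are open
independently with probability $p\in\,]0,1[$, and $\omega$ denotes the
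configuration. We write $S\con T$ if an open path, possibly of length zero, joins
the vertex sets $S$ and $T$. The open cluster of the origin is $\cC$, and
$\theta(p):=\PP_p(|\cC|=\infty)$. With $|\cdot|$ the maximum norm on $\zd$, we set
$B_n(z):=\{x:|x-z|\le n\}$ and $\partial B_n(z):=\{x:|x-z|=n\}$. The critical
one-arm probability is
\[
 \pi(n):=\PP_{p_c}\bigl(0\con\partial B_n(0)\bigr).
\]
We refer to \cite{Gri} for the BK inequality and Russo's formula. Constants
$c,C\in\,]0,\infty[$ may change from line to line. They depend only on $d$ and on
the constants in \eqref{tail}, \eqref{H1} and \eqref{H2} below.

For every $d\ge2$ there is $\alpha\in\,]0,1/2[$ such that
\begin{equation}\label{tail}
 \PP_{p_c}(|\cC|\ge n)\le Cn^{-\alpha}\qquad\text{for all } n>0.
\end{equation}
This is classical for $d=2$ and is Cor.~1 in \cite{Feng} for $d\ge3$. For
$d\ge11$ it holds for every $\alpha<1/2$ \cite{BA,FH}. In particular, all critical
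clusters are finite almost surely.

\begin{defn}
The \emph{Neumann Laplacian} acts on $\varphi\in\ell^2(\zd)$ by
\[
 \Delta\varphi(x):=\sum_{y:\,\{x,y\}\text{ open}}\bigl(\varphi(x)-\varphi(y)\bigr).
\]
Its \emph{integrated density of states} at the critical point is
$N(E):=\EE_{p_c}\langle\delta_0,\mathbf{1}_{[0,E]}(\Delta)\delta_0\rangle$.
The \emph{lower spectral exponent} is
\[
 \kappa:=\liminf_{E\downarrow0}\frac{\ln[N(E)-N(0)]}{\ln E}.
\]
\end{defn}

Our first result identifies the mean-field value and shows that it is never
exceeded.

\begin{thm}\label{alld}
For every $d\ge2$ one has $1/2<\kappa\le1$. If $d\ge11$, then $\kappa=1$.
\end{thm}

The strict inequalities require the following information on critical connection
probabilities.

\begin{defn}
We say that \emph{condition \textup{(H)}} holds if there are $0<a'\le a<1$ and
$K\in\mathbb{N}$ such that, for all integers $1\le r\le R$ and all $x\in\zd$,
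\begin{gather}
 c\,(r/R)^{a}\le\pi(R)/\pi(r)\le C\,(r/R)^{a'},\label{H1}\\
 \PP_{p_c}\bigl(0\con x\text{ in }B_{K|x|}(0)\bigr)\ge c\,\pi(|x|)^2.\label{H2}
\end{gather}
\end{defn}

For $d=3$, condition (H) is contained in Thm.~1.1 of \cite{GLZ}. For $d=2$ it is
a classical consequence of Russo--Seymour--Welsh theory, see \cite{Kes,BCKS}.
Our main results are the next two theorems.

\begin{thm}\label{strict}
Let $d\in\{2,3\}$ or, more generally, assume \textup{(H)}. Then $\kappa<1$. More
precisely, there is $\sigma\in\,]0,1[$ such that
\begin{equation}\label{Gamma}
 \Gamma(E):=\int_{[E,\infty[}\frac{\mathrm{d}N(\lambda)}{\lambda}\ \ge\ c\,E^{-\sigma}
\end{equation}
for all sufficiently small $E>0$, and $\kappa\le1-\sigma$.
\end{thm}

\begin{thm}\label{beta}
Let $d\in\{2,3\}$ or, more generally, assume \textup{(H)}. Then there is
$b\in\,]0,1[$ such that
\[
 \theta(p)\ge c\,(p-p_c)^{b}\qquad\text{for all } p\in\,]p_c,1[\,.
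\]
\end{thm}

\begin{rems}\leavevmode
\begin{enumerate}
\item The papers \cite{Feng,GLZ} are recent preprints, and the proof in \cite{GLZ}
uses an annulus estimate from a companion paper announced there as in
preparation. We use \cite{GLZ} only through \eqref{H1} and \eqref{H2}.
\item We do not prove that the lower limit defining $\kappa$ is a limit. The bound
\eqref{Gamma} holds at all small energies, but we obtain
$N(E)-N(0)\ge E^{1-\sigma/2}$ only along a sequence $E\downarrow0$.
Theorem~\ref{beta} has no such restriction.
\item By the symmetry in \cite{KM,MS}, the statements about $\kappa$ carry over to
the Dirichlet Laplacian at its upper spectral edge $4d$.
\item The strict inequalities are also expected for $d=4,5$. We do not prove them
there.
\end{enumerate}
\end{rems}

\section{Proof of Theorem~\ref{alld}}\label{allproof}

If $\kappa>1$, then $\Gamma$ is bounded. Hence the theorem follows from

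\begin{lem}\label{alldlemma}
Let $d\ge2$, and let $\alpha\in\,]0,1/2[$ satisfy \eqref{tail}. Then
\begin{equation}\label{upper}
 N(E)-N(0)\le C\,E^{(1+\alpha)/(2-\alpha)}\qquad\text{for all } E\in\,]0,1],
\end{equation}
and $\Gamma(E)\to\infty$ as $E\downarrow0$.
\end{lem}

We first introduce the objects used in all our proofs. Given $h>0$, colour each
vertex \emph{green} with probability $1-\e^{-h}$, independently of everything
else, as in \cite{AB}. Let $\cG$ be the set of green vertices, and put
\[
 \cO:=\{x:x\con\cG\},\qquad
 M\equiv M(p,h):=\PP_p(0\in\cO)=\EE_p\bigl[1-\e^{-h|\cC|}\bigr].
\]
By \eqref{tail},
\begin{equation}\label{Mbound}
 M(p_c,h)\le Ch^{\alpha}.
\end{equation}

\begin{defn}
If $0\notin\cO$, the edges between $\cC$ and $\cO$ are called \emph{contact
edges}, and the \emph{contact set} $X$ consists of their endpoints in $\cC$. If
$0\in\cO$, there are no contact edges and $X:=\varnothing$. We write $I(p,h)$ for
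the expected number of contact edges.
\end{defn}

The contact edges are the closed pivotal edges for $\{0\con\cG\}$. Almost surely
$\cC$ is finite on $\{0\notin\cO\}$, and $\EE_p|X|\le I(p,h)$.

Fix an edge at the origin, remove it, and let $\cA$, $\cA'$ be the clusters of its
two endpoints. Translating each possible contact edge to the origin gives
\begin{equation}\label{Iformula}
 I(p,h)=2d(1-p)\,\EE_p\psi_h,\qquad
 \psi_h:=\mathbf{1}_{\{\cA\ne\cA'\}}\,|\cA|\,\e^{-h|\cA|}\bigl(1-\e^{-h|\cA'|}\bigr),
\end{equation}
where $\psi_h:=0$ if $\cA$ is infinite. Both $\psi_h$ and $\e^{-h|\cC|}$ are
uniform limits of functions of finitely many edges. So $I$ and $M$ are continuous
in $p$. Moreover,
\begin{equation}\label{psibound}
 \psi_h\le\min\{W,1/h\},\qquad W:=\mathbf{1}_{\{\cA\ne\cA'\}}\min\{|\cA|,|\cA'|\}.
\end{equation}

The next lemma will be applied both to $\zd$ and to finite graphs with parallel
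edges.

\begin{lem}\label{hybrid}
Let $\omega,\omega'$ be independent Bernoulli configurations with parameter $p$ on
a locally finite graph. Let $S$ be the $\omega$-cluster of a vertex $o$, and let
$O$ be the set of vertices joined in $\omega$ to a given set $Z$. On
$\{o\notin O\}$, let $\widetilde\omega$ agree with $\omega$ on the edges that have
an endpoint in $S$ and none in $O$, and with $\omega'$ elsewhere.

Conditionally on $o\notin O$, the configuration $\widetilde\omega$ is Bernoulli
with parameter $p$. If an $\widetilde\omega$-open path from $o$ leaves $S$ for
good, it does so along an edge from $S$ to $O$. This edge and all later ones are
$\omega'$-open.
\end{lem}

\begin{proof}
Exploring $O$ from $Z$ examines only edges with an endpoint in $O$. Given $O$, the
other edges are thus still independent with parameter $p$. Among them, the
exploration of $S$ examines precisely the set $F$ of edges on which
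$\widetilde\omega$ copies $\omega$. Filling in all remaining edges from $\omega'$
yields the product law.

The edge by which the path last leaves $S$ is $\omega$-closed and
$\widetilde\omega$-open. So it is not in $F$, and it ends in $O$. Later edges have
no endpoint in $S$ and are not in $F$ either.
\end{proof}

From now on $\omega'$ is an independent copy of $\omega$, and $\PP_p$ also denotes
the joint law of $(\omega,\omega',\cG)$. Take $o=0$ and $Z=\cG$ in
Lemma~\ref{hybrid}. An infinite self-avoiding path leaves the finite set $\cC$ for
good, so
\begin{equation}\label{global}
 (1-M)\,\theta(p)\le\PP_p(X\con\infty\text{ in }\omega').
\end{equation}
The right-hand side is at most $\theta(p)\,\EE_p|X|$. Dividing by $\theta(p)$ for
$p>p_c$ and using continuity, we recover the mean-field bound
\begin{equation}\label{meanfield}
 I(p,h)\ge1-M(p,h)\qquad\text{for } p\ge p_c.
\end{equation}

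\begin{proof}[Proof of Lemma~\ref{alldlemma}]
Let $p=p_c$. Translation invariance gives
\begin{equation}\label{mtp}
 \EE f(0)=\EE\Bigl[|\cC|^{-1}\sum_{x\in\cC}f(x)\Bigr]
\end{equation}
for every translation-covariant random field $f\ge0$. In particular,
$N(E)-N(0)=\EE[\nu(E)/|\cC|]$, where $\nu(E)$ counts the eigenvalues of $\Delta$
on $\cC$ in $]0,E]$. The positive eigenvalues $\lambda_k$ on $\cC$ are related to
the effective resistance $R$ by \cite{GM}
\begin{equation}\label{kirchhoff}
 \sum_k\frac1{\lambda_k}=\frac1{2|\cC|}\sum_{x,y\in\cC}R(x,y).
\end{equation}
Here $R(x,y)$ is at most the graph distance $\dist(x,y)$ in $\cC$. It is at least
the number of \emph{bridges} between $x$ and $y$, that is, of edges whose removal
separates them.

\emph{Divergence of $\Gamma$.} By \eqref{kirchhoff}, $\lambda_k\ge|\cC|^{-2}$ for
all $k$. A bridge whose two sides have $s$ and $s'$ vertices contributes
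$ss'/(s+s')\ge\frac12\min\{s,s'\}$ to the lower bound on \eqref{kirchhoff}.
Restricting to $|\cC|\le m$ and using \eqref{mtp}, we find
\begin{equation}\label{bridges}
 \Gamma(m^{-2})\ge\frac{dp_c}2\,\EE\bigl[W;\ |\cA|+|\cA'|\le m\bigr]
 \qquad\text{for all } m\ge1.
\end{equation}
If $\Gamma$ were bounded, $W$ would be integrable. Since $\cA'$ is finite,
$\psi_h\to0$ as $h\downarrow0$. Dominated convergence would then give
$I(p_c,h)\to0$, contrary to \eqref{meanfield} and \eqref{Mbound}.

\emph{Upper bound.} We claim that, for $m\ge1$ and $h=1/m$,
\begin{equation}\label{Lbound}
 L(m):=\EE\bigl[\dist(0,\cG);\ 0\in\cO\bigr]\le\frac{2M^2}{1-\e^{-h}}
 \le Cm^{1-2\alpha}.
\end{equation}
Let $D_u:=\dist(u,\cG\setminus\{u\})$, measured along open paths. To each green
$u$ with $D_u<\infty$ assign the vertices at graph distance less than $D_u/2$ from
$u$ that lie on a shortest path from $u$ to $\cG\setminus\{u\}$. There are at
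least $D_u/2$ of them. By the triangle inequality no vertex is assigned twice. An
assigned vertex has edge-disjoint connections to two different green vertices, an
event of probability at most $M^2$ by the BK inequality. Translation invariance
gives $(1-\e^{-h})\,\EE[D_0;D_0<\infty]\le2M^2$, and \eqref{Lbound} follows.

Let $n$ be a power of $2$, and take $h=1/n$. If $Z:=\cC\cap\cG$ is non-empty,
impose zero boundary values on $Z$. The inverse of the resulting operator has
trace $\sum_{x\in\cC}R(x,Z)$. So, by interlacing,
\[
 \nu(E)\le|Z|+E\sum_{x\in\cC}\dist(x,Z).
\]
Given $\omega$ with $|\cC|\ge n$, the set $Z$ is non-empty with probability at
least $1/2$. Thus
\[
 \EE\bigl[\nu(E)/|\cC|;\ |\cC|\ge n\bigr]\le2n^{-1}\PP(|\cC|\ge n)+2E\,L(n).
\]
If instead $m\le|\cC|<2m$ and $h=1/m$, then each $y\in\cC$ is the only green
vertex of $\cC$ with probability at least $c/|\cC|$. From
$\nu(E)\le E\sum_k\lambda_k^{-1}$, \eqref{kirchhoff} and \eqref{mtp} we get
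\[
 \EE\bigl[\nu(E)/|\cC|;\ m\le|\cC|<2m\bigr]\le CE\,L(m).
\]
Summing over the powers $m<n$ of $2$ yields
$N(E)-N(0)\le C(n^{-1-\alpha}+En^{1-2\alpha})$. The choice of $n$ within a factor
$2$ of $E^{-1/(2-\alpha)}$ proves \eqref{upper}.
\end{proof}

\section{Proofs of Theorems~\ref{strict} and~\ref{beta}}\label{strictproof}

Both theorems follow from an improvement of \eqref{meanfield}, whose proof is
deferred to Section~\ref{keyproof}.

\begin{lem}\label{key}
Assume \textup{(H)}. There are $c,\varepsilon\in\,]0,1[$ such that
\[
 I(p,h)\ge c\,2^{\varepsilon J}
\]
whenever $J\ge1$ is an integer, $0\le p-p_c\le2^{-dJ}$ and $M(p,h)<2^{-(d+1)J}$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{strict}]
Take $p=p_c$ and the largest admissible $J$ in Lemma~\ref{key}. By
\eqref{Mbound}, this gives $I(p_c,h)\ge ch^{-\varepsilon'}$ for small $h$, where
$\varepsilon':=\varepsilon\alpha/(d+1)$. On the other hand, \eqref{Iformula},
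\eqref{psibound}, \eqref{bridges} and \eqref{tail} imply
\[
 I(p_c,h)\le C\,\Gamma(m^{-2})+Ch^{-1}\PP_{p_c}(|\cC|>m/2)
 \le C\,\Gamma(m^{-2})+Ch^{-1}m^{-\alpha}.
\]
With $m=E^{-1/2}$ and $h=m^{-\alpha}$ we obtain \eqref{Gamma} for
$\sigma:=\alpha\varepsilon'/2$.

If $0<k<\kappa$, then $k<1$ and $N(\lambda)-N(0)=O(\lambda^k)$. Therefore
\[
 \Gamma(E)\le\int_E^\infty\frac{N(\lambda)-N(0)}{\lambda^2}\,\mathrm{d}\lambda
 =O(E^{k-1}),
\]
and \eqref{Gamma} forces $k\le1-\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{beta}]
A contact edge is pivotal for $\{0\con\cG\text{ in }B_n(0)\}$ for all large $n$.
Russo's formula for these events and Fatou's lemma give
\begin{equation}\label{russo}
 M(p,h)\ge\int_{p_c}^{p}I(s,h)\,\mathrm{d}s.
\end{equation}
By monotonicity of $\theta$ it suffices to treat small $\delta:=p-p_c$. Let $J$ be
the largest integer with $2^{(d+1)J}\le\delta^{-1/2}$. Then $J\ge1$ and
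$\delta\le2^{-dJ}$. If $\theta(p)\ge2^{-(d+1)J}$, we have
$\theta(p)\ge\delta^{1/2}$.

Otherwise recall that $M(p,h)\downarrow\theta(p)$ as $h\downarrow0$. For small $h$
we then have $M(s,h)<2^{-(d+1)J}$ for all $s\le p$. Inserting Lemma~\ref{key} into
\eqref{russo} and letting $h\downarrow0$, we arrive at
\[
 \theta(p)\ge c\,\delta\,2^{\varepsilon J}\ge c\,\delta^{1-\varepsilon/(2d+2)}.\qedhere
\]
\end{proof}

\section{Proof of Lemma~\ref{key}}\label{keyproof}

Throughout this section we assume (H) and $p\ge p_c$. We quote Thm.~2 of
\cite{Feng} as

\begin{prop}\label{feng}
Consider independent bond percolation, with arbitrary edge probabilities, on a
finite graph which may have parallel edges. Let $o$ be a vertex and let $A,T$ be
vertex sets with $o\notin A$ and $\PP(o\con A)>0$. Then
\[
 \PP(o\not\con T\mid o\con A)\le\max_\gamma\PP(\gamma\not\con T)^{1/3}.
\]
Here $\gamma$ runs over the vertex sets of all self-avoiding paths from $o$ that
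end at their first visit to $A$. These paths are deterministic and need not be
open.
\end{prop}

Since $1-(1-t)^{1/3}\ge t/3$, the proposition implies
\begin{equation}\label{glue}
 \PP(o\con T)\ge\tfrac13\,\PP(o\con A)\,\min_\gamma\PP(\gamma\con T).
\end{equation}
To use this we need to hit deterministic paths. The following second-moment
argument is adapted from Sec.~2 of \cite{GLZ}. Set $K_1:=4K+2$.

\begin{lem}\label{paths}
Let $n\ge1$ and $U:=B_{K_1n}(z)$. Let $\gamma,\gamma'$ be lattice paths in
$B_{2n}(z)$ from $B_n(z)$ to $\partial B_{2n}(z)$, and let $y\in B_{2n}(z)$. Then
\[
 \PP_p(y\con\gamma\text{ in }U)\ge c\,\pi(n),\qquad
 \PP_p(\gamma\con\gamma'\text{ in }U)\ge c.
\]
\end{lem}

\begin{proof}
By monotonicity we may take $p=p_c$. All connections are understood within $U$.
Pick $w_i\in\gamma$ with $|w_i-z|=i$ for $n\le i\le2n$. For $T\subset U$ let
$P_i:=\PP(w_i\con T)$, and let $Y$ be the number of $i$ with $w_i\con T$.

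Suppose $w_i\con T$ and $w_k\con T$. If $w_i\not\con w_k$, the two connections
occur disjointly. Otherwise take a self-avoiding open path from $w_i$ to $w_k$,
and follow an open path from $T$ until it first meets it, at $v$ say. One of
$w_i,w_k$ has distance at least $|i-k|/2$ from $v$. Its connection to $v$ is
edge-disjoint from the connection of the other point to $T$. The BK inequality
gives
\[
 \PP(w_i\con T,\ w_k\con T)\le P_iP_k+(P_i+P_k)\,\pi\bigl(\lceil|i-k|/2\rceil\bigr).
\]
Since $a<1$ in \eqref{H1}, we have $\sum_{m=0}^n\pi(m)\le Cn\pi(n)$. Hence
\begin{equation}\label{second}
 \PP(\gamma\con T)\ge\frac{(\EE Y)^2}{\EE Y^2}\ge\frac{\EE Y}{\EE Y+Cn\pi(n)}.
\end{equation}
For $T=\{y\}$ we have $|y-w_i|\le4n$, so (H) gives $\EE Y\ge cn\pi(n)^2$. This
proves the first claim. For $T=\gamma'$ the first claim gives
$\EE Y\ge cn\pi(n)$, and \eqref{second} proves the second.
\end{proof}

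An \emph{$i$-cube} is a set $2^iv+\{0,\dots,2^i-1\}^d$ with $v\in\zd$ and $i\ge0$.
For a finite set $Y\subset\zd$ let $n_i(Y)$ be the number of $i$-cubes that meet
it. We put
\[
 \pi_i:=\pi(2^i),\qquad
 H_j(Y):=\Bigl(\sum_{i=0}^j\frac{\pi_i}{n_i(Y)}\Bigr)^{-1},\qquad
 H_j(\varnothing):=0.
\]
The next lemma replaces the union bound that led to \eqref{meanfield}. Its
advantage is that the contributions of all scales add up in $1/H_j$.

\begin{lem}\label{capacity}
Let $\varnothing\ne Y\subset U\subset\zd$ be finite, with $|y-v|\ge2^j$ for all
$y\in Y$ and $v\notin U$. Then
\[
 \PP_p(Y\con U^{c})\le C\,H_j(Y)\,\max_{y\in Y}\PP_p(y\con U^{c}).
\]
\end{lem}

\begin{proof}
Let $k(x,y)$ be the sum of $\pi_i$ over those $i\le j$ for which $x$ and $y$ lie
in the same $i$-cube. It vanishes if $|x-y|\ge2^j$, and the upper bound in
\eqref{H1} gives $k(x,y)\le C\pi(|x-y|)$. Let $\mu$ minimise
$\sum_{x,y}k(x,y)\mu(x)\mu(y)$ among probability measures on $Y$, and call the
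minimum $\mathcal{E}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{energy}
 \mathcal{E}=\sum_{i=0}^j\pi_i\sum_{i\text{-cubes }Q}\mu(Q)^2\ge\frac1{H_j(Y)}.
\end{equation}
Varying $\mu$ towards a point mass shows that $\sum_yk(x,y)\mu(y)\ge\mathcal{E}$
for every $x\in Y$.

Let $\gamma$ be a lattice path from some $x\in Y$ to $U^c$. If $0<|x-y|<2^j$,
Lemma~\ref{paths} with $z=x$ and $n=\lceil|x-y|/2\rceil$ gives
$\PP_p(y\con\gamma)\ge c\,k(x,y)$. For all other $y$ this is trivial. Thus
\begin{equation}\label{potential}
 \sum_{y\in Y}\mu(y)\,\PP_p(y\con\gamma)\ge c\,\mathcal{E}.
\end{equation}

Now contract $U^c$ to a vertex $o$; this preserves \eqref{potential}. Add a new
vertex $t$ and join it to each $y\in Y$ by an edge that is open with probability
$s\mu(y)$. Apply \eqref{glue} with $A=Y$ and $T=\{t\}$. The paths $\gamma$
occurring there avoid $t$. For every vertex set $S\not\ni t$,
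\[
 \PP(S\con t)=s\sum_{y\in Y}\mu(y)\,\PP(S\con y\text{ off }t)+O(s^2).
\]
Dividing by $s$ and letting $s\downarrow0$ therefore yields
\[
 \sum_{y\in Y}\mu(y)\,\PP_p(y\con U^c)\ge c\,\mathcal{E}\;\PP_p(Y\con U^c).
\]
Together with \eqref{energy}, this is the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{key}]
By continuity we may assume $p>p_c$. The event $\{0\con\partial B_{2^i}(0)\}$ with
$i\le J$ depends on at most $C2^{dJ}$ edges, and $p-p_c\le2^{-dJ}$. Hence
\begin{equation}\label{stable}
 \PP_p\bigl(0\con\partial B_{2^i}(0)\bigr)\le(p/p_c)^{C2^{dJ}}\pi_i\le C\pi_i.
\end{equation}
For the contact set $X$ define
\[
 \Phi_i:=\EE_p\,n_i(X)\in\,]0,\infty[\,,\qquad S_j:=\sum_{i=0}^j\frac{\pi_i}{\Phi_i}.
\]
Then $I(p,h)\ge\Phi_0=\pi_0/S_0$. We show that $S_J$ is bounded and that $S_j$
grows geometrically in $j$.

\smallskip
\emph{Step 1: the bound on $S_J$.} The Cauchy--Schwarz inequality gives
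\[
 H_j(Y)\le S_j^{-2}\sum_{i=0}^j\pi_i\,n_i(Y)\,\Phi_i^{-2}
\]
for every finite $Y$. The right-hand side is additive when $Y$ is split along
$j$-cubes. Taking expectations, we get
\begin{equation}\label{jensen}
 \EE_pH_j(X)\le\frac1{S_j},\qquad
 \EE_p\sum_{j\text{-cubes }Q}H_j(X\cap Q)\le\frac1{S_j}.
\end{equation}
Letting $U\uparrow\zd$ in Lemma~\ref{capacity} shows
$\PP_p(Y\con\infty)\le CH_J(Y)\theta(p)$. Since $X$ is independent of $\omega'$
and $M\le1/2$, we infer from \eqref{global} that
$\theta(p)/2\le C\theta(p)/S_J$. As $\theta(p)>0$,
\begin{equation}\label{top}
 S_0\le S_1\le\dots\le S_J\le C.
\end{equation}

\smallskip
\emph{Step 2: cubes near the origin or near a green vertex.} Fix $1\le j\le J$ and
put $r:=2^j$. In every $j$-cube $Q$ fix a vertex $z=z_Q$. Then $B_r(z)$ contains
$Q$ and all its neighbours. Call $Q$ \emph{free} if $B_{2K_1r}(z)$ contains
neither the origin nor a green vertex.

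At most $C$ cubes have $0\in B_{2K_1r}(z)$. Each of them meets $X$ with
probability at most $\PP_p(\cO\cap B_r(z)\ne\varnothing)\le Cr^dM$. Any other
non-free cube that meets $X$ contains a vertex of $\cC$ within distance $Cr$ of a
green vertex, while $\cC$ itself has no green vertex. The expected number of such
vertices is at most $Cr^dh\,\EE_p[|\cC|\e^{-h|\cC|}]\le Cr^dM$, because
$t\e^{-t}\le1-\e^{-t}$. Therefore
\begin{equation}\label{nonfree}
 \sum_Q\PP_p(Q\text{ not free},\ Q\cap X\ne\varnothing)\le Cr^dM\le C2^{-j}
 \le C\,\frac{\pi_j}{S_j}.
\end{equation}
Here we used the assumption on $M$, then \eqref{H1} and \eqref{top}.

\smallskip
\emph{Step 3: a local form of \eqref{global}.} Let $K_1r<\ell\le2K_1r$ and
$\Lambda:=B_\ell(z)$. We claim that
\begin{equation}\label{local}
 \PP_p(Q\text{ free},\ Q\cap X\ne\varnothing)
 \le C\,\PP_p(X\cap\Lambda\con\partial\Lambda\text{ in }\omega').
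\end{equation}
Condition on $\cG$ and on the states in $\omega$ of the \emph{exterior} edges,
those with at most one endpoint in $\Lambda$. Suppose that $Q$ is free. Identify
two vertices of $\partial\Lambda$ if open exterior edges join them to each other,
or join both of them to $\cG$. This turns $\Lambda$ into a finite graph, and we
write $\mathbf{P}$ for the conditional law, under which its edges are independent.

Let $o$ and $g$ be the classes joined by open exterior edges to the origin and to
$\cG$, respectively. We may assume that both exist and that these edges do not
join the origin to $\cG$, since otherwise $Q\cap X=\varnothing$. Then $0\in\cO$ if
and only if $o\con g$. If $o\not\con g$, the clusters of $o$ and $g$ are the
images of $\cC\cap\Lambda$ and $\cO\cap\Lambda$.

Put $q:=\mathbf{P}(o\con g)$ and $A:=B_r(z)$. We apply \eqref{glue} first to $o$
with $T=\{g\}$, and then to $g$ with $T=\gamma$. This gives
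\[
 q\ge\tfrac19\,\mathbf{P}(o\con A)\,\mathbf{P}(g\con A)\,
 \min_{\gamma,\gamma'}\mathbf{P}(\gamma\con\gamma'),
\]
where $\gamma$ and $\gamma'$ lead from $o$ and $g$ to $A$. Each of them contains a
lattice path in $B_{2r}(z)$ from $\partial B_{2r}(z)$ to $A$. Since
$B_{K_1r}(z)\subset\Lambda$, the minimum is at least $c$ by Lemma~\ref{paths}.

If $Q$ meets $X$, then $o$ and $g$ lie in different clusters, both of which meet
$A$. So the BK inequality yields
\[
 \mathbf{P}(Q\cap X\ne\varnothing)
 \le\min\bigl\{\mathbf{P}(o\con A)\,\mathbf{P}(g\con A),\ 1-q\bigr\}\le C\,q(1-q).
\]
Now apply Lemma~\ref{hybrid} to the finite graph, with $Z=\{g\}$. With probability
$q(1-q)$ we have $o\not\con g$ in $\omega$ and $o\con g$ in $\widetilde\omega$. In
that case an $\omega'$-open path leads from a vertex of $X\cap\Lambda$ to $g$. Up
to its first visit to $\partial\Lambda$ it is a lattice path. Hence
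$q(1-q)\le\mathbf{P}(X\cap\Lambda\con\partial\Lambda\text{ in }\omega')$, and
\eqref{local} follows by integration.

\smallskip
\emph{Step 4: averaging over $\ell$.} For $i\le j$, call an $i$-cube $Q'$
\emph{active} if $X\cap Q'$ is joined in $\omega'$ to a vertex at distance at
least $2^i$ from $Q'$. By Lemma~\ref{capacity} and \eqref{stable}, this has
probability at most $C\pi_iH_i(X\cap Q')$ given $X$. By \eqref{jensen}, the
expected number of active $i$-cubes is at most $C\pi_i/S_i$.

Fix $Q$. We count the values of $\ell$ for which the event on the right of
\eqref{local} occurs. For each of them choose $x\in X\cap B_\ell(z)$ joined to
$\partial B_\ell(z)$ in $\omega'$, and put $s:=\ell-|x-z|\ge0$. A given $x$
accounts for at most two values of $\ell$ with $s\le1$. If $s\ge2$, let $i$ be the
largest integer in $[0,j]$ with $2^{i+1}\le s$. Then the $i$-cube of $x$ is
active, and $s\le2K_12^i$. So a given active $i$-cube accounts for at most $C2^i$
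values of $\ell$.

Each point and each $i$-cube meets $B_{2K_1r}(z_Q)$ for at most $C$ cubes $Q$.
Averaging \eqref{local} over the $K_1r$ values of $\ell$ and summing over $Q$, we
obtain
\[
 \sum_Q\PP_p(Q\text{ free},\ Q\cap X\ne\varnothing)
 \le C2^{-j}\Bigl(\Phi_0+\sum_{i=0}^j2^i\frac{\pi_i}{S_i}\Bigr)
 \le C\sum_{i=0}^j2^{i-j}\frac{\pi_i}{S_i}.
\]
Add \eqref{nonfree} and use $\pi_i\le C2^{a(j-i)}\pi_j$ from \eqref{H1}. With
$\xi:=2^{a-1}<1$, the result is
\begin{equation}\label{recursion}
 \frac1{S_j-S_{j-1}}=\frac{\Phi_j}{\pi_j}\le C_*\sum_{i=0}^j\frac{\xi^{\,j-i}}{S_i}
 \qquad\text{for } 1\le j\le J,
\end{equation}
where $C_*$ does not depend on $j$, $J$, $p$ or $h$.

\smallskip
\emph{Step 5: geometric growth.} Let
\[
 \rho:=\min\bigl\{\xi^{-1/2},\ 1+(1-\sqrt\xi\,)/C_*\bigr\}\in\,]1,2[\,.
\]
We prove $S_j\ge\rho^jS_0$ for $j\le J$ by induction. Suppose this holds for all
indices below $j$. Then $S_j\ge S_{j-1}\ge\rho^{j-1}S_0$. Since
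$\xi\rho\le\sqrt\xi$, the sum in \eqref{recursion} is at most
\[
 \frac1{\rho^{j-1}S_0}\sum_{m\ge0}\xi^{m/2}=\frac1{(1-\sqrt\xi\,)\,\rho^{j-1}S_0}.
\]
Hence $S_j-S_{j-1}\ge(\rho-1)\rho^{j-1}S_0$, which completes the induction.
Finally, \eqref{top} gives
\[
 I(p,h)\ge\frac{\pi_0}{S_0}\ge\frac{\pi_0\,\rho^J}{S_J}\ge c\,\rho^J.
\]
This is the assertion with $\varepsilon:=\log_2\rho$.
\end{proof}

\end{document}
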